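# Posterior contraction of the horseshoe and other global–local priors in high-dimensional regression with nuisance parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the horseshoe prior in sparse linear regression with $p\ge n$ in its default form, with a half-Cauchy hyperprior on the global scale and Jeffreys' prior on the noise level. For every design matrix, the posterior contracts in squared prediction loss at the rate $s\log^2p$, where $s$ is the sparsity. This follows from a general theorem for Gaussian models with nuisance parameters in the mean and covariance. For global–local priors of tail index below two, a lower bound on the evidence gives contraction up to one logarithmic factor, whatever the hyperprior.

The rate cannot be improved, even for designs whose restricted isometry constants tend to zero. The default horseshoe posterior is therefore not minimax under the usual design conditions, although it is minimax for isotropic Gaussian designs. Tail index two is a sharp threshold: with lighter tails, the posterior can be inconsistent even when all true coefficients vanish.

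## 1 Introduction

The frequentist theory of Bayesian sparse regression is well developed for priors with point masses at zero. Castillo, Schmidt-Hieber and van der Vaart (2015) obtained the squared prediction rate $s\log p$, which is the minimax order when $s$ is at most a power of $p$ smaller than one (Verzelen, 2012; Guo et al., 2024). Gao, van der Vaart and Zhou (2020) gave a framework that needs no condition on the design, and Jeong and Ghosal (2020) allowed general nuisance parameters. Recent work treats generalized linear models (Li and Lu, 2026) and sampling (Kumar et al., 2026).

Much applied work uses a continuous prior instead, above all the horseshoe of Carvalho, Polson and Scott (2010). Its global scale receives a vague hyperprior, so that the data determine the sparsity. The theory for it is far less complete.

- In the normal means model with known variance, van der Pas, Kleijn and van der Vaart (2014) proved contraction for a tuned global scale. Van der Pas, Szabó and van der Vaart (2017) treated a truncated hyperprior.
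- In regression, Song and Liang (2017) obtained the optimal rate under sparse eigenvalue conditions, with the global scale held at a small negative power of $p$.
- Other results for regression temper the likelihood and also fix the scale (Dalalyan and Tsybakov, 2008; Chakraborty, Bhattacharya and Mallick, 2020).

Jeong and Ghosal (2020, Remark 1) leave continuous shrinkage priors aside. To our knowledge, no contraction rate has been known for the default horseshoe posterior with $p\ge n$.

The obstacle is the following. The usual proofs for an untempered posterior require the prior to give exponentially small mass to vectors that are not nearly sparse. The default horseshoe gives such vectors almost all of its mass. The data must exclude them, and under an arbitrary design the global scale need not even be identifiable.

We work in the model of Jeong and Ghosal (2020), with all observations stacked:
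$$Y=X\theta+\xi_\eta+\varepsilon,\qquad \varepsilon\sim \mathrm N_n(0,\Delta_\eta).\tag{1}$$
Here $\eta$ is a nuisance parameter of any dimension. For the default prior in ordinary linear regression, our results are as follows, with the loss measured by $\|X(\theta-\theta_0)\|^2/\sigma_0^2$ or its $\ell_2$ analogue.

| Local scales | Design | Posterior loss |
|---|---|---|
| Tail index below 2, including the horseshoe | Every design | $\lesssim s\log^2p$ (Theorem 2) |
| Horseshoe | Certain nearly isometric designs | $\gtrsim s\log^2p$ (Theorem 3) |
| Horseshoe | Isotropic Gaussian | Minimax order $s\log p$ (Theorem 4) |
| Tail index above 2 | Isotropic Gaussian, large $p$ | Order $n$ (Theorem 5) |

The upper bound comes from Theorem 1, which covers model (1) and every hyperprior. Its proof rests on a dichotomy. For each value of the global scale, either $X\theta$ is close to a combination of few columns, or the prior is so diffuse that it gives the neighborhood of the truth exponentially small mass. Heavy tails make these two cases exhaustive.

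Several tools are borrowed. The testing framework is that of Ghosal, Ghosh and van der Vaart (2000). The selection of columns uses volume sampling (Deshpande et al., 2006; Dereziński, Khanna and Mahoney, 2020). Concentration comes from the self-bounding inequality (Boucheron, Lugosi and Massart, 2013). Lower bounds on the evidence use the mean-field form of Jensen's inequality. The closest negative results that we know concern the normal means model (Bhattacharya et al., 2016; Castillo and Mismer, 2018).

### 1.1 Global–local priors

A global–local prior has the form
$$\theta_j=\tau\lambda_jZ_j,\qquad j=1,\dots,p.\tag{2}$$
The $Z_j$ are standard normal, the $\lambda_j>0$ are identically distributed, and all are independent of one another and of $(\tau,\eta)$.

**Example 1 (Half-$t$ local scales).** Let $\lambda_j$ be half-$t$ with $\nu$ degrees of freedom. The tail index is $\nu$, and $\nu=1$ gives the horseshoe.

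**Example 2 (Other heavy-tailed priors).** The Strawderman–Berger prior and the generalized double Pareto prior with shape one also have tail index one.

**Example 3 (Finite variance).** The Bayesian lasso and half-$t$ scales with $\nu>2$ have a finite moment of some order greater than two.

### 1.2 Outline

Section 2 fixes notation and priors. Section 3 gives the contraction rates, and Section 4 examines their optimality. Section 5 treats specific nuisance parameters. The proofs are in the appendices.

## 2 Setup, notation and prior specification

### 2.1 Notation

We write $\|\cdot\|$ for the Euclidean norm, and $\|\cdot\|_{\rm sp}$ and $\|\cdot\|_{\rm F}$ for the spectral and Frobenius norms. The columns of $X$ are $X_j$, and $\|X\|_*=\max_j\|X_j\|$. For $T\subset\{1,\dots,p\}$, $P_T$ is the projection onto the span of $X_T$. The smallest scaled singular value is
$$\phi_2(t)=\inf\{\|Xv\|/(\|X\|_*\|v\|): v\ne0\text{ has at most }t\text{ nonzero entries}\}.$$

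The density of $\mathrm N(0,\Sigma)$ is $\varphi_\Sigma$. Model (1) has law $\mathbb P_{\theta,\eta}$ and density $p_{\theta,\eta}$. The true law is $\mathbb P_0=\mathrm N_n(\mu_0,\Delta_0)$, with density $p_0$ and expectation $\mathbb E_0$. For a random design, these also include the law of $X$. Limits are taken as $n\to\infty$, and $c,C$ denote positive constants that may change from line to line.

### 2.2 Prior for the coefficients

Let $\psi(x)=-\log\mathbb E\,e^{-\lambda_1^2x^2/2}$. We assume the following.

**(C1)** There are $\alpha\in(0,2)$ and $A_0\ge1$ such that $\psi(bx)\le A_0b^\alpha\psi(x)$ for all $x>0$ and $b\ge1$.

Suppose that $\mathbb P(\lambda_1>y)\asymp y^{-\alpha}$ as $y\to\infty$, with $\alpha<2$, and that $\mathbb P(\lambda_1<y)$ lies between two positive powers of $y$ as $y\to0$. Then $\psi(x)\asymp\log(1+x^\alpha)$, so (C1) holds. This covers Example 1 with $\nu<2$, and Example 2.

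For the ordinary model $Y=X\theta+\varepsilon$ with $\varepsilon\sim\mathrm N_n(0,\sigma^2I)$, the *default prior* is (2) with
$$d\Pi(\sigma)=d\sigma/\sigma,\qquad \tau=\sigma\gamma,\qquad \gamma\sim\text{half-Cauchy}(0,\bar\gamma).\tag{3}$$
The usual choice is $\bar\gamma=1$. Piironen and Vehtari (2017) recommend a smaller value, which Theorem 2 also covers.

## 3 Posterior contraction rates

### 3.1 Arbitrary designs and nuisance parameters

Give $(\tau,\eta)$ any joint probability distribution, and choose units so that $\|\Delta_0\|_{\rm sp}\le1$. Let $k\to\infty$ with $k\le p$ and $k=o(n)$, and put $u=\log(ep/k)$.

**(C2)** $\mathbb P_0\big(\int (p_{\theta,\eta}/p_0)(Y)\,d\Pi\ge e^{-k}\big)\to1$.

**(C3)** There are a constant $\kappa\ge1$ and sets $\mathcal H_n$ with $\Pi(\eta\notin\mathcal H_n)\le e^{-2k}$ such that:

- $\|\Delta_\eta\|_{\rm sp}\le\kappa\max\{1,\operatorname{tr}(\Delta_\eta)/n\}$ on $\mathcal H_n$;
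- $\{\xi_\eta:\eta\in\mathcal H_n\}$ is covered by $e^{ku}$ balls of radius $\sqrt{ku}$.

Condition (C2) is the standard consequence of prior mass on a Kullback–Leibler neighborhood (Ghosal and van der Vaart, 2007, Lemma 10). Condition (C3) imposes no entropy bound on the covariance matrices and no lower bound on their eigenvalues.

**Theorem 1 (Contraction rate).** *Under (C1)–(C3), there is a constant $K$, depending only on $A_0,\alpha,\kappa$, such that for every sequence of designs*
$$\mathbb E_0\Pi\big(\|X\theta+\xi_\eta-\mu_0\|^2>Kk\log(ep/k)\mid Y\big)\to0 .$$

The hyperprior on $\tau$ and the sparsity of the truth enter only through (C2).

### 3.2 The default prior and recovery

Let $\mu_0=X\theta_0$ and $\Delta_0=\sigma_0^2I$.

**(C4)** The vector $\theta_0$ has at most $s\ge1$ nonzero entries, $n\le p$ and $s\log p=o(n)$. For a constant $L$, we have $p^{-L}\le\bar\gamma\|X\|_*\le p^L$ and $\|X\|_*\|\theta_0\|_\infty\le\sigma_0p^L$.

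The polynomial bound on $\theta_0$ is of the same kind as condition (C3) of Jeong and Ghosal (2020).

**Theorem 2 (Default prior).** *Use the default prior with half-$t$ local scales and $0<\nu<2$, and assume (C4).*

*(a) For every design, $\mathbb E_0\Pi(\|X(\theta-\theta_0)\|^2>K\sigma_0^2s\log^2p\mid Y)\to0$, where $K$ depends only on $\nu$ and $L$.*

*(b) If $s\log^2p=o(n)$, then $\mathbb E_0\Pi(|\sigma^2/\sigma_0^2-1|>\delta\mid Y)\to0$ for every $\delta>0$.*

*(c) For each $\phi\in(0,1]$ there are constants $M,K'$ such that $\phi_2(Ms\log p)\ge\phi$ implies*
$$\mathbb E_0\Pi\big(\|\theta-\theta_0\|^2>K'\sigma_0^2s\log^2p/\|X\|_*^2\mid Y\big)\to0 .$$

## 4 Optimality

Throughout this section $\bar\gamma=1$. In Sections 4.1 and 4.2 the prior is the default horseshoe, and we assume the following.

**(C5)** For some $c_\star\in(0,1)$, we have $\log p\le s\le p^{1-c_\star}$. Also $n\le p$ and $s\log^2p=o(n)$.

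### 4.1 The additional logarithm is necessary

**Theorem 3 (Suboptimality).** *Assume (C5) and $s\log^3p=o(n)$. There are deterministic designs $X$ and $s$-sparse vectors $\theta_0$, with $\|\theta_0\|_\infty\le\sigma_0\sqrt{(\log p)/n}$, that have the following properties.*

*(a) For each fixed $M$, the eigenvalues of $X_T^\top X_T/n$ are $1+O(1/\sqrt{\log p})$, uniformly over $|T|\le Ms$.*

*(b) For some constant $a>0$,*
$$\mathbb E_0\Pi\big(\min\{\|X(\theta-\theta_0)\|^2,\ n\|\theta-\theta_0\|^2\}\le a\sigma_0^2s\log^2p\mid Y\big)\to0 .$$

Thus the rate in Theorem 2(a) is exact in the worst case, and no compatibility or restricted isometry condition of order $s$ removes the loss.

Informally, the mechanism is as follows. Raising $\tau$ until the null coefficients carry energy $s\log^2p$ costs only $e^{-Cs\log p}$ in evidence. A very weak correlation between the null and active columns lets these coefficients explain part of the signal, which repays the cost.

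### 4.2 Isotropic designs

**Theorem 4 (Optimal contraction).** *Assume (C5), and let $X$ have independent standard normal entries. If $\theta_0$ is $s$-sparse and $\|\theta_0\|_\infty\le\sigma_0p^L$ for a constant $L$, then for every $M_n\to\infty$,*
$$\mathbb E_0\Pi\big(\|\theta-\theta_0\|^2>M_n\sigma_0^2(s\log p)/n\mid Y\big)\to0 .$$

This is the minimax rate, since $\log(p/s)\asymp\log p$ under (C5).

### 4.3 The tail threshold

**Theorem 5 (Inconsistency).** *Use the default prior with $\mathbb E\lambda_1^{2+\delta}<\infty$ for some $\delta>0$. Let $X$ have independent standard normal entries, let $\theta_0=0$, and assume $n^4=o(p^{\delta/(2+\delta)})$. Then, in posterior probability,*
$$\|X(\theta-\theta_0)\|^2/(n\sigma_0^2)\to1,\qquad\sigma^2/\sigma_0^2\to0 .$$

For half-$t$ scales the two theorems meet at $\nu=2$. When $\nu<2$, the posterior is consistent for every design once $s\log^2p=o(n)$. When $\nu>2$, it fits pure noise as soon as $p\ge n^C$ for some $C>4\nu/(\nu-2)$.

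**Remark.** Theorem 3 concerns the posterior distribution. We do not know whether the posterior mean attains $s\log p$ for every design. The boundary case $\nu=2$ is also not settled here.

## 5 Applications

In this section the local scales are half-$t$ with $\nu<2$, and $\tau\sim\text{half-Cauchy}(0,\bar\gamma)$ is independent of $\eta$. The design is arbitrary. We assume (C4) with $\sigma_0=1$, and the eigenvalues of $\Delta_0$ lie in $[c,1]$.

**Corollary 1 (Unknown covariance matrix).** *Let $\mu_0=X\theta_0$. Let the errors consist of $n/m$ independent $\mathrm N_m(0,\Sigma)$ vectors, with $m$ fixed, and give $\Sigma$ an inverse Wishart prior. Then $\|X(\theta-\theta_0)\|^2$ contracts at the rate $s\log^2p$.*

**Corollary 2 (Partial linear model).** *Let $\mu_0=X\theta_0+(g_0(z_i))_{i\le n}$, where $g_0$ is $\beta$-Hölder on $[0,1]$ for some $\beta>0$, and let the errors be homoskedastic. Model $g$ by $J\asymp(n/\log p)^{1/(2\beta+1)}$ B-splines of order at least $\beta$, with equally spaced knots and standard normal coefficients. Give $\sigma^2$ an inverse gamma prior. Then $\|X\theta+\xi_\eta-\mu_0\|^2$ contracts at the rate $(s+J)\log^2p$.*

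**Corollary 3 (Approximate sparsity).** *Let $\mu_0$ be any vector with $B=\|X\theta_0-\mu_0\|^2=o(n)$. Let the errors be homoskedastic, and give $\sigma^2$ an inverse gamma prior. Then $\|X\theta-\mu_0\|^2$ contracts at the rate $(s\log p+B)\log p$.*

## Appendix A. Proofs of the main results

We repeatedly use the following consequence of Fubini's theorem.

**Lemma 1.** *Suppose (C2) holds, $\mathbb P_0(\mathcal G)\to1$, and $\int_{\mathcal B}\mathbb P_{\theta,\eta}(\mathcal G)\,d\Pi=o(e^{-k})$. Then $\mathbb E_0\Pi(\mathcal B\mid Y)\to0$.*

We call such a set $\mathcal B$ *negligible*. For a random design, $\mathcal B$ may depend on $X$; its indicator then goes inside the probability. Standard facts labelled (F1)–(F4) are collected in Appendix C.

### A.1 Proof of Theorem 1

Fix $\tau$. Let $A$ be the matrix with columns $a_j=\tau\lambda_jX_j/\sqrt u$, and define
$$H=A^\top(I+AA^\top)^{-1}A,\qquad d=\operatorname{tr}H,\qquad\bar d=\mathbb E(d\mid\tau),$$
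$$F(\tau)=-\log\mathbb E\big(e^{-\|X\theta\|^2/(2u)}\mid\tau\big).$$
Both alternatives of the dichotomy are governed by $F(\tau)$.

**Lemma 2 (Sparse approximation).** *We have $\bar d\le3F(\tau)$. Given $\tau$, with prior probability at least $1-e^{-t}$ there is a set $T$ such that*
$$u|T|+\|(I-P_T)X\theta\|^2\le u(8\bar d+4t).$$

*Proof.* Let $M_j=I+AA^\top-a_ja_j^\top$ and $q_j=a_j^\top M_j^{-1}a_j$. Then $H_{jj}=q_j/(1+q_j)$. Let $d_j$ be the value of $d$ when $\lambda_j$ is set to zero. Since $M_j\succeq I$, the Sherman–Morrison formula gives
$$0\le d-d_j=\frac{a_j^\top M_j^{-2}a_j}{1+q_j}\le H_{jj}\le1 .$$
Hence $\sum_j(d-d_j)\le d$, and (F1) yields
$$\log\mathbb E(e^{xd}\mid\tau)\le(e^x-1)\bar d,\qquad x\in\mathbb R.\tag{4}$$
Also $e^{-F(\tau)}=\mathbb E\det(I+AA^\top)^{-1/2}\le\mathbb E e^{-d/2}$. Taking $x=-1/2$ in (4) gives $\bar d\le3F(\tau)$.

Now fix all $\lambda_j$ and $Z_j$. Draw $T$ with probability proportional to $\det(A_T^\top A_T)$. We have $\sum_Tx^{|T|}\det(A_T^\top A_T)=\det(I+xAA^\top)$, and differentiation at $x=1$ gives $\mathbb E_T|T|=d$.

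Apply the same identity at $x=1$ to $A$ with an extra column $y$, and subtract:
$$\sum_T\det(A_T^\top A_T)\|(I-P_T)y\|^2=\det(I+AA^\top)\,y^\top(I+AA^\top)^{-1}y .$$
For $y=AZ=X\theta/\sqrt u$, this shows that some $T$ satisfies
$$|T|+\|(I-P_T)X\theta\|^2/u\le W:=d+Z^\top HZ .$$
The eigenvalues of $H$ lie in $[0,1]$. Therefore
$$\mathbb E(e^{W/4}\mid\tau,\lambda)=e^{d/4}\det(I-H/2)^{-1/2}\le e^{3d/4}.$$
By (4), $\mathbb E(e^{W/4}\mid\tau)\le e^{2\bar d}$. Markov's inequality completes the proof. ∎

**Lemma 3 (Small balls).** *Under (C1), for all $\mu\in\mathbb R^n$, $R>0$ and $b\ge1$,*
$$\Pi(\|X\theta-\mu\|^2\le R\mid\tau)\le\exp\Big\{\frac{R}{2b^2u}-\frac{F(\tau)}{A_0b^\alpha}\Big\}.$$

*Proof.* Let $g\sim\mathrm N_n(0,I)$, so that $e^{-\|x\|^2/(2v)}=\mathbb E_g e^{ig^\top x/\sqrt v}$. Integrating over $\theta$ gives
$$\mathbb E\big(e^{-\|X\theta-\mu\|^2/(2v)}\mid\tau\big)\le\mathbb E_g\exp\Big\{-\sum_j\psi\big(\tau|X_j^\top g|/\sqrt v\big)\Big\},$$
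with equality when $\mu=0$. For $v=u$, the right side is thus $e^{-F(\tau)}$. For $v=b^2u$, condition (C1) and Jensen's inequality bound it by $e^{-F(\tau)/(A_0b^\alpha)}$. Now apply Markov's inequality. ∎

*Proof of Theorem 1.* Let $\xi^{(l)}$ be the centers of the cover in (C3). Let $P_{T,l}$ be the projection onto the span of $X_T$ and $\xi^{(l)}-\mu_0$. Define $\mathcal G$ as the event that
$$\|Y-\mu_0\|^2\le2n,\qquad\|P_{T,l}(Y-\mu_0)\|^2\le12(|T|+k)u\quad\text{for all }T,l.$$
We have $\binom pt\le e^{tu+k}$. By (F2), the second requirement fails with $\mathbb P_0$-probability at most
$$e^{ku}\sum_{t\ge0}e^{tu+k}\,2^{(t+1)/2}e^{-3(t+k)u}\to0 .$$
Hence $\mathbb P_0(\mathcal G)\to1$.

*Large covariance matrices.* Suppose $\eta\in\mathcal H_n$ and $D=\|\Delta_\eta\|_{\rm sp}>8\kappa$. Then $\operatorname{tr}\Delta_\eta\ge nD/\kappa$ by (C3). For every $\theta$ and large $n$,
$$\mathbb P_{\theta,\eta}(\mathcal G)\le e^{2n/D}\det(I+2\Delta_\eta/D)^{-1/2}\le e^{-n/(4\kappa)}\le e^{-2k}.$$
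It remains to consider $(\tau,\eta)$ with $\eta\in\mathcal H_n$ and $\|\Delta_\eta\|_{\rm sp}\le8\kappa$. Fix such a pair and put
$$h=X\theta+\xi_\eta-\mu_0,\qquad Q=u\{24F(\tau)+8k\}.$$

*Distant points can be tested.* By Lemma 2, outside conditional prior probability $e^{-2k}$ there is $T$ with $u|T|+\|(I-P_T)X\theta\|^2\le Q$. Choose $l$ with $\|\xi_\eta-\xi^{(l)}\|^2\le ku$. Then $\|P_{T,l}h\|\ge\|h\|-2\sqrt Q$, whereas $\|P_{T,l}(Y-\mu_0)\|\le5\sqrt Q$ on $\mathcal G$.

Project $Y-\mu_0$ onto the direction of $P_{T,l}h$. With $C_2=(7+4\sqrt\kappa)^2$, we obtain
$$\|h\|^2\ge C_2Q\quad\Longrightarrow\quad\mathbb P_{\theta,\eta}(\mathcal G)\le\exp\Big\{-\frac{(\|h\|-7\sqrt Q)^2}{16\kappa}\Big\}\le e^{-Q}\le e^{-2k}.$$

*Diffuse priors miss the remaining ball.* Since $\alpha<2$, we may define $b\ge1$ by $b^{2-\alpha}=32A_0C_2$. Put $C_3=4A_0b^\alpha$. If $F(\tau)>C_3k$, then $Q\le32uF(\tau)$, and Lemma 3 gives
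$$\Pi(\|h\|^2<C_2Q\mid\tau,\eta)\le\exp\{-F(\tau)/(2A_0b^\alpha)\}\le e^{-2k}.$$

Let $K=C_2(24C_3+8)$ and $\mathcal B=\{F(\tau)>C_3k\}\cup\{\|h\|^2>Kku\}$. The preceding bounds give $\int_{\mathcal B}\mathbb P_{\theta,\eta}(\mathcal G)\,d\Pi\le5e^{-2k}$. Lemma 1 proves the theorem, and also shows that
$$\mathbb E_0\Pi(F(\tau)>C_3k\mid Y)\to0.\tag{5}$$
∎

### A.2 Proof of Theorem 2

**Lemma 4 (Evidence).** *Let $n\le p$ and $\|X\|_*=1$, let the local scales be half-$t_\nu$, and let the eigenvalues of $\Delta_0$ lie in $[c,1]$. Let $\theta_*$ be $s$-sparse, $s\ge1$, with $\|\theta_*\|_\infty\le p^L$. Suppose $\mu_*=X\theta_*+\xi_*$ satisfies $\|\mu_*-\mu_0\|^2\le B\le n$. Put $\tau_*=p^{-2-2/\nu}$, and assume*
$$\Pi\big(\tau\in[\tau_*,2\tau_*],\ \|\xi_\eta-\xi_*\|\le1/p,\ \|\Delta_\eta-\Delta_0\|_{\rm sp}\le1/p\big)\ge e^{-D}.$$
*Then (C2) holds for every $k\ge C(s\log p+B+D)$.*

*Proof.* Take $\tau\in[\tau_*,2\tau_*]$. By (F4), the event $\{|\theta_j-\theta_{*j}|\le p^{-2}\}$ has probability at least $1-1/(2p)$ when $\theta_{*j}=0$, and at least $p^{-C}$ otherwise. Thus $\|X(\theta-\theta_*)\|\le1/p$ with probability at least $p^{-Cs}$.

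On the resulting parameter set, $p_{\theta,\eta}(Y)\ge c\,\varphi_{\Delta_0}(Y-\mu_*)$ whenever $\|Y-\mu_*\|^2\le6n$. The latter event has probability tending to one. Finally, $\log\{\varphi_{\Delta_0}(Y-\mu_*)/p_0(Y)\}$ has law $\mathrm N(-B'/2,B')$ for some $B'\le CB$. ∎

*Proof of Theorem 2.* By rescaling, assume $\sigma_0=\|X\|_*=1$. Lemma 4 gives (C2) with $k_0=Cs\log p$, using only $\sigma\in[1,2]$.

We first truncate the improper prior. Under the prior predictive law given $\sigma$, we have $Y=\sigma Y'$, where the law of $Y'$ does not depend on $\sigma$. Moreover $\mathbb P(\|Y'\|\le x)\le x$, and $\mathbb E\|Y'\|^{a}\le p^C$ for $a=\min(\nu,1)/2$.

The event $\{1\le\|Y\|\le p^C\}$ has $\mathbb P_0$-probability tending to one. Its predictive probability given $\sigma$ is at most $p^{C'}\min(\sigma^{a},\sigma^{-1})$. Hence $\{|\log\sigma|>M'k_0\}$ is negligible for a large constant $M'$. From now on, restrict the prior to the complement and normalize it. Then (C2) holds with $k=2k_0$, and (C3) holds with $\kappa=1$.

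(a) This is Theorem 1.

(b) Use $\mathcal G=\{|\,\|Y-\mu_0\|^2/n-1|\le\delta/2\}$. By (a), we may assume $\|X(\theta-\theta_0)\|^2=o(n)$. If $|\sigma^2-1|>\delta$, chi-squared concentration gives $\mathbb P_{\theta,\sigma}(\mathcal G)\le e^{-cn}=o(e^{-k})$.

(c) By (5), we may assume $\bar d\le3C_3k$. Let $x=\tau/\sqrt u$, and let $t$ be the smallest integer exceeding $12C_3k/\phi^2$. Take $M$ large enough that $t\le Ms\log p$.

Suppose that $p\,\mathbb P(\lambda_1>1/x)\ge2t$. With probability at least $1/2$, there are then $t$ local scales exceeding $1/x$. In that case $A^\top A$ has a $t\times t$ principal submatrix bounded below by $\phi^2I$, and interlacing gives $d\ge t\phi^2/2$. This implies $\bar d>3C_3k$, a contradiction. Therefore $px^\nu\le Ck$.

Apply Lemma 2 to the augmented design $(X^\top,I_p)^\top$. Its value of $d$ is at most $\sum_j\min(1,2x^2\lambda_j^2)$, which has expectation at most $Cpx^\nu\le Ck$. Outside a set of prior mass $e^{-2k}$, there is thus a $Ck$-sparse vector $\theta'$ with
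$$\|X(\theta-\theta')\|^2+\|\theta-\theta'\|^2\le Cku .$$
After enlarging $M$, we have $\phi\|\theta'-\theta_0\|\le\|X(\theta'-\theta_0)\|$. Combining these bounds with (a) proves (c). ∎

### A.3 Proofs of Theorems 3 and 4

Take $\sigma_0=1$, divide $X$ by $\sqrt n$, and multiply $\theta$ and $\tau$ by $\sqrt n$. Let $S$ be a set of size $s$ containing the support of $\theta_0$, and put $N=S^c$ and $q=p-s$. Define
$$c_0=c_\star/2,\qquad\zeta^2=(c_0/4)\log p .$$
We keep the truncated prior and the number $k\asymp s\log p$ from Section A.2.

Let $\pi_\tau$ be the prior density of $\theta_j$ given $\tau$, or its product over several coordinates. Let $h$ now denote the half-Cauchy density with scale $\sqrt n$. On $\sigma\in[1/2,2]$, the prior density of $(\sigma,\tau)$ is within constant factors of a fixed multiple of $h(\tau)$. Also $h\ge p^{-C}$ on $(0,1]$.

For every constant $C$, the set
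$$\{\tau>p^{-c_0},\ \|\theta_N\|^2\le Cs\log^2p\}\tag{6}$$
is negligible. Indeed, given such a $\tau$, the number of $j\in N$ with $|\theta_j|>1$ is binomial with mean at least $cp^{1-c_0}\gg s\log^2p$. The prior mass of (6) is therefore at most $\exp(-cp^{1-c_0})$.

The next lemma bounds the evidence contributed by the null coordinates.

**Lemma 5.** *Fix $K\ge1$. Let $X_N$ have $q$ independent $\mathrm N_n(0,\Gamma)$ columns, with $\operatorname{tr}\Gamma=1$. Let $0<\tau\le p^{-c_0}$, and let $y$ be a fixed vector satisfying*
$$\omega:=y^\top\Gamma y\in[1,1+K/\zeta^2],\qquad\|\Gamma y\|\zeta^2\le1 .$$
*Define*
$$\Lambda(y,\tau)=\int e^{y^\top X_N\beta-\|X_N\beta\|^2/2}\,\pi_\tau(\beta)\,d\beta,\qquad\mathcal E=q\int_{-\zeta}^{\zeta}t^2\pi_\tau(t)\,dt\asymp q\tau\zeta,$$
*and put $w=\mathcal E/\zeta^2+(\|\Gamma y\|^2+\|\Gamma\|_{\rm F}^2)\mathcal E^2$. For large $p$,*
$$\log\Lambda(y,\tau)\ge\tfrac12(\omega-1)\mathcal E-C_1\mathcal E/\zeta^2-C_K\|\Gamma y\|^2\mathcal E^2-\Xi .$$
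*Here $C_1\ge1$ is an absolute constant, $\Xi\ge0$, and $\mathbb E\Xi\le C_K\{(1+w)^{3/4}+w/\log p\}$.*

*Proof.* The coordinates of $z=X_N^\top y$ are independent $\mathrm N(0,\omega)$. Define
$$f(x)=\int_{-\zeta}^\zeta e^{xt-t^2/2}\pi_\tau(t)\,dt .$$
Let $Q_z$ be the product measure on $[-\zeta,\zeta]^q$ whose $j$th factor has density $e^{z_jt-t^2/2}\pi_\tau(t)/f(z_j)$. Jensen's inequality gives
$$\log\Lambda\ge\sum_j\log f(z_j)-\tfrac12\mathbb E_{Q_z}\big(\|X_N\beta\|^2-\|\beta\|^2\big).\tag{7}$$

*The first term.* By symmetry, $f\ge f(0)\ge1/2$. Hence $\log f\ge(f-1)-(f-1)^2$. Gaussian integration and (F4) give
$$q\{\mathbb Ef(z_1)-1\}=q\int_{-\zeta}^{\zeta}\big(e^{(\omega-1)t^2/2}-1\big)\pi_\tau(t)\,dt-q\,\Pi(|\theta_1|>\zeta\mid\tau).$$
This is at least $\tfrac12(\omega-1)\mathcal E-C_1\mathcal E/\zeta^2$, and its absolute value is at most $C_K\mathcal E/\zeta^2$. Similarly,
$$\operatorname{Var}f(z_1)\le e^K\iint_{[-\zeta,\zeta]^2}\{\cosh(\omega tt')-1\}\pi_\tau(t)\pi_\tau(t')\,dt\,dt'\le C_K(\mathcal E/q)^2e^{2\zeta^2}.$$
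Since $e^{2\zeta^2}=p^{c_0/2}$ and $\mathcal E/q\le Cp^{-c_0}\zeta$, we obtain $q\,\mathbb E\{f(z_1)-1\}^2\le w/\log p$ for large $p$. Thus the first term of (7) is at least $q\{\mathbb Ef(z_1)-1\}$ minus a nonnegative error with expectation at most $\sqrt w+w/\log p$.

*The second term.* Draw $\beta$ from $Q_z$. The pairs $(z_j,\beta_j)$ are independent, with density at most
$$2e^{(\omega-1)t^2/2}\varphi_\omega(x-\omega t)\pi_\tau(t)\,1\{|t|\le\zeta\}.$$
By symmetry, $z_j\mathbb E(\beta_j\mid z_j)\ge0$, so the bound $1/f\le2$ may also be used for this moment. We obtain
$$\mathbb E\|\beta\|^2\le C_K\mathcal E,\qquad0\le\mathbb Ez^\top\beta\le C_K\mathcal E,\qquad\operatorname{Var}(z^\top\beta)\le C_K\zeta^2\mathcal E .$$

Write $X_N=\Gamma yz^\top/\omega+\tilde X$. The matrix $\tilde X$ is independent of $(z,\beta)$, and its columns are independent centered Gaussian vectors with covariance at most $\Gamma$. Then
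$$\|X_N\beta\|^2-\|\beta\|^2=\frac{\|\Gamma y\|^2(z^\top\beta)^2}{\omega^2}+\frac{2(z^\top\beta)\,y^\top\Gamma\tilde X\beta}{\omega}+\big(\|\tilde X\beta\|^2-\|\beta\|^2\big).$$
We bound the three summands in turn.

- The first is at most $C_K\|\Gamma y\|^2\mathcal E^2$ plus a nonnegative variable with mean at most $C_K\|\Gamma y\|^2\zeta^2\mathcal E\le C_K\sqrt w$.
- By Cauchy–Schwarz, the second has absolute mean at most $2\{\|\Gamma y\|^2\mathbb E(z^\top\beta)^2\}^{1/2}\{\|\Gamma\|_{\rm F}\mathbb E\|\beta\|^2\}^{1/2}\le C_K(1+w)^{3/4}$.
- Given $\beta$, the third has nonpositive mean and standard deviation at most $\sqrt2\|\Gamma\|_{\rm F}\|\beta\|^2$. Its positive part therefore has mean at most $C_K\sqrt w$.

Substituting these bounds in (7) proves the lemma. ∎

*Proof of Theorem 3.* We construct a random design and then select a realization. Put
$$b^2=(c_0/2)\log p,\qquad n_1=\lceil sb^2\rceil,\qquad n_2=n-n_1,\qquad\rho^2=8C_1/\zeta^2 .$$
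For $j\in S=\{1,\dots,s\}$, let $X_j$ be the $j$th coordinate vector and let $\theta_{0j}=b$. Let the other columns be independent $\mathrm N_n(0,\Gamma)$, where
$$\Gamma=\operatorname{diag}\Big(\frac{\rho^2}{n_1}I_{n_1},\ \frac{1-\rho^2}{n_2}I_{n_2}\Big).$$
Denote the two row blocks of $X_N$ by $V$ and $W$, and those of $Y$ by $Y^{(1)}$ and $Y^{(2)}$. The response is independent of $X_N$, and
$$\|Y^{(1)}\|^2=\{2+o_P(1)\}n_1,\qquad\|Y^{(2)}\|^2=n_2+O_P(\sqrt n).$$

*The design.* By (F3) and a union bound, with probability tending to one the following holds for all $s\le t\le s\log p$ and all $t$-sparse vectors $v$:
$$\|Vv_N\|\le C\rho\sqrt{t/s}\,\|v_N\|,\qquad\big|\|Wv_N\|^2-\|v_N\|^2\big|\le\big(\rho^2+C\sqrt{t\log p/n}\big)\|v_N\|^2 .$$
Since $\rho\asymp1/\sqrt{\log p}$, this gives (a).

*The denominator.* Let $v_0>0$ be a small constant, and put $\tau_1=v_0n_1/(\rho^2q\zeta)$. Consider the window
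$$\sigma\in[1,1+1/n],\qquad\tau\in[\tau_1,2\tau_1],\qquad\|\theta_S\|_\infty\le1 .$$
Its prior mass is at least $p^{-C}2^{-s}=e^{-o(n_1)}$. With $r=Y-X_S\theta_S$, the likelihood integrated over $\theta_N$ equals $\varphi_{\sigma^2I}(r)\Lambda(r/\sigma,\tau/\sigma)$.

Uniformly on the window, $\varphi_{\sigma^2I}(r)/\varphi_I(Y)\ge e^{-o_P(n_1)}$. Apply Lemma 5 with $y=r/\sigma$ and $K=16C_1$. Its quantities satisfy
$$\omega-1=\rho^2\{1+o_P(1)\},\qquad\rho^2\mathcal E\asymp v_0n_1,\qquad w=O(n_1),$$
$$\|\Gamma y\|^2\mathcal E^2\le3(\rho^2\mathcal E)^2/n_1+o(n_1),$$
with probability tending to one. The last bound uses $s\log^3p=o(n)$.

The lemma gives
$$\log\Lambda\ge\rho^2\mathcal E/4-3C_K(\rho^2\mathcal E)^2/n_1-o(n_1)-\Xi,\qquad\mathbb E(\Xi\mid Y)=o(n_1).$$
Fix $v_0$ so small that the first two terms sum to at least $c\,v_0n_1$. Jensen's inequality over the window and Markov's inequality yield
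$$\int p_{\theta,\sigma}(Y)\,d\Pi\ge\varphi_I(Y)\exp\{c\,v_0n_1-o_P(n_1)\}.\tag{8}$$

*The numerator.* Let $R=a'v_0n_1/\rho^2\asymp s\log^2p$, where $a'>0$ is a small constant. By Theorem 2(b) and (6), there is a sequence $\delta_n\to0$ such that it suffices to treat
$$\mathcal B=\{\|\theta_N\|^2\le R,\ |\sigma^2-1|\le\delta_n,\ \tau\le p^{-c_0}\}.$$
The expectation of the likelihood over $X_N$ is
$$\varphi_{\sigma^2I+\|\theta_N\|^2\Gamma}(Y-X_S\theta_S).$$
We compare it with $\varphi_I(Y)$ block by block. The second block contributes at most
$$\sup_{v>0}\varphi_{vI}(Y^{(2)})/\varphi_I(Y^{(2)})=e^{O_P(1)}.$$
In the first block, the variance $v_1=\sigma^2+\rho^2\|\theta_N\|^2/n_1$ satisfies $|v_1-1|\le a'v_0+\delta_n$. Its contribution is therefore at most
$$\exp\{3(a'v_0+\delta_n)n_1\}\prod_{j\in S}\exp\{(Y_j\theta_j-\theta_j^2/2)/v_1\}.$$

The $j$th factor is at most $e^{2|Y_j|}$ when $|\theta_j|\le1$, and is always at most $e^{Y_j^2}$. Also $\Pi(|\theta_j|>1\mid\tau)\le Cp^{-c_0}$ and $Y_j^2\le c_0\log p+2\varepsilon_j^2$. The prior integral of the product is thus at most
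$$\prod_{j\in S}\big(e^{2|Y_j|}+Ce^{2\varepsilon_j^2}\big)=e^{O_P(s\sqrt{\log p})}=e^{o_P(n_1)}.$$
Markov's inequality gives
$$\int_{\mathcal B}p_{\theta,\sigma}(Y)\,d\Pi\le\varphi_I(Y)\exp\{3a'v_0n_1+o_P(n_1)\}.$$
For small $a'$, comparison with (8) shows that $\mathbb E_0\Pi(\|\theta_N\|^2\le R\mid Y)\to0$.

Finally, for every fixed $\theta_N\ne0$, the event $\{\|W\theta_N\|^2\le\|\theta_N\|^2/4\}$ has probability at most $e^{-cn}$. The corresponding parameter set is negligible by Lemma 1. Since $\|X(\theta-\theta_0)\|\ge\|W\theta_N\|$, assertion (b) holds on average over the design. It therefore holds for a sequence of realizations that also satisfy (a). ∎

*Proof of Theorem 4.* By (F3), Theorem 2(c) applies with $\phi=1/2$. Together with Theorem 2(b) and (6), it allows us to assume
$$\sigma\in[1/2,2],\qquad\|\theta-\theta_0\|^2\le n,\qquad\tau\le p^{-c_0}.$$
Put $\zeta_1^2=128\log p$ and $T=S\cup\{j:|\theta_j|>\zeta_1\}$. Decompose $\|\theta-\theta_0\|^2=E+U$, where
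$$E=\|(\theta-\theta_0)_T\|^2,\qquad U=\|\theta_{T^c}\|^2 .$$

*Large coordinates.* Let $\mathcal G$ be the event that $\|P_{T'}(Y-X\theta_0)\|^2\le8|T'|\log p$ for all $T'$. By (F2), $\mathbb P_0(\mathcal G)\to1$.

Under $\mathbb P_{\theta,\sigma}$, the vector $Y-X\theta_0$ is the sum of $f=X_T(\theta-\theta_0)_T$ and a $\mathrm N(0,vI)$ vector independent of $X_T$, with $v\le5$. Outside probability $e^{-cn}$, we have $\|f\|^2\ge E/2$.

If $E\ge128s\log p$, then $8|T|\log p\le E/8$. Projecting onto $f$ gives $\mathbb P_{\theta,\sigma}(\mathcal G)\le e^{-cn}+e^{-E/80}$. By Lemma 1, the posterior concentrates on
$$E\le Cs\log p,\qquad|T\setminus S|\le Cs.\tag{9}$$

*The denominator.* Define
$$r=Y-X_S\theta_S,\qquad\ell(\theta_S)=\sup_{v>0}\varphi_{vI}(r),\qquad\tau_0=s\sqrt{\log p}/p,$$
$$G(\tau)=\int_{\|\theta_S-\theta_{0,S}\|^2\le Cs\log p}\ell(\theta_S)\pi_\tau(\theta_S)\,d\theta_S,\qquad\bar G=\int_0^{\tau_0}G(\tau)h(\tau)\,d\tau .$$
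These quantities are independent of $X_N$. On the domain of integration, $\|r\|^2/n=1+o_P(1)$ uniformly.

Restrict $\sigma$ to the interval on which $\|r\|^2/(n\sigma^2)\in[1,1+1/n]$. This interval has length at least $c/n$, and on it $\varphi_{\sigma^2I}(r)\ge\ell(\theta_S)/2$. Apply Lemma 5 with $\Gamma=I/n$, $y=r/\sigma$ and $\tau\le\tau_0$. Then $\mathcal E\le Cs\log p$, and $w\le Cs$ because $s\log^2p=o(n)$. Hence $\log\Lambda\ge-Cs-\Xi$, where $\Xi$ has conditional mean at most $Cs$ given $(X_S,Y)$.

Now use Jensen's inequality over $(\tau,\theta_S,\sigma)$, with weights that do not depend on $X_N$. Since $\log n\le s$,
$$\int p_{\theta,\sigma}(Y)\,d\Pi\ge\bar G\,e^{-O_P(s)}.\tag{10}$$

*Small coordinates.* For $j\in N$, put $x_j=a\theta_j^2/\zeta_1^2$ if $|\theta_j|\le\zeta_1$, and $x_j=-1$ otherwise. For a sufficiently small constant $a>0$, (F4) gives
$$\mathbb E(e^{x_j}\mid\tau)\le1+(Ca-c)\tau/\zeta_1\le e^{-c\tau/(2\zeta_1)}.$$
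Consequently,
$$\Pi(|T\setminus S|\le Cs,\ U\ge M_ns\log p\mid\tau)\le\exp\{Cs-cM_ns-c\,s\tau/\tau_0\}.\tag{11}$$

The expectation of the likelihood over $X_N$ is $\varphi_{(\sigma^2+\|\theta_N\|^2/n)I}(r)\le\ell(\theta_S)$. Consider the posterior numerator over the set where (9) holds and $U\ge M_ns\log p$. Its conditional expectation given $(X_S,Y)$ is at most a constant times the integral of (11) against $G(\tau)h(\tau)\,d\tau$.

The range $\tau\le\tau_0$ contributes at most $\bar G e^{Cs-cM_ns}$. For $\tau>\tau_0$, compare with $\tau'\in[\tau_0/2,\tau_0]$ using the last inequality in (F4). This gives $G(\tau)\le(2\tau/\tau_0)^sp^C\bar G$. Since $\sup_{x\ge1}(2x)^se^{-csx}\le e^{Cs}$ and $\log p\le s$, this range obeys the same bound.

By (10) and Markov's inequality, the posterior probability of the set is at most $\exp\{O_P(s)-cM_ns\}\to0$. Combining this with (9) and returning to the original units proves the theorem. ∎

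### A.4 Proof of Theorem 5

Take $\sigma_0=1$, and define
$$\Sigma=I+\gamma^2\sum_j\lambda_j^2X_jX_j^\top,\qquad v=1+\gamma^2\sum_j\lambda_j^2 .$$
We have
$$\mathbb E\big(\|\Sigma/v-I\|_{\rm F}^2\mid\gamma,\lambda\big)\le2n^2\frac{\max_j\lambda_j^2}{\sum_j\lambda_j^2}=n^2O_P(p^{-\delta/(2+\delta)}).$$
Thus $n\|\Sigma/v-I\|_{\rm sp}\to0$ and $v\to\infty$ in probability, under the prior and the law of the design.

After integrating out $\theta$ and $\sigma$, the posterior density of $(\gamma,\lambda)$ relative to its prior is proportional to
$$\ell=(\det\Sigma)^{-1/2}\big(Y^\top\Sigma^{-1}Y/\|Y\|^2\big)^{-n/2}.$$
This expression is unchanged when $\Sigma$ is rescaled, so $\ell\to1$ in probability. It is also the density of the direction of a $\mathrm N(0,\Sigma)$ vector relative to the uniform distribution, evaluated at $Y/\|Y\|$. That direction is uniform under $\mathbb P_0$, so $\ell$ has expectation one.

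Scheffé's lemma gives $\mathbb E_0\int|\ell-1|\,d\Pi\to0$. Hence the posterior of $(\gamma,\lambda)$ approaches its prior in total variation. In particular, the two limits above also hold in posterior probability.

Given $(\gamma,\lambda,Y)$, the variable $\sigma^2$ is distributed as $Y^\top\Sigma^{-1}Y/\chi^2_n$, which is $O_P(1/v)$. Given $\sigma$ as well,
$$Y-X\theta\sim\mathrm N\big(\Sigma^{-1}Y,\ \sigma^2(I-\Sigma^{-1})\big).$$
Therefore $\|Y-X\theta\|^2=O_P(n/v)=o_P(n)$. Since $\|Y\|^2/n\to1$, both assertions follow. ∎

## Appendix B. Proofs for the applications

Rescale so that $\|X\|_*=1$. In each case we apply Lemma 4 with $\theta_*=\theta_0$, followed by Theorem 1.

*Corollary 1.* We have $\|\Delta_\eta\|_{\rm sp}\le m\operatorname{tr}(\Delta_\eta)/n$, so (C3) holds with $\kappa=m$. Lemma 4 applies with $B=0$ and $D=C\log p$. ∎

*Corollary 2.* There is a spline with bounded coefficients that is uniformly within $CJ^{-\beta}$ of $g_0$ (de Boor, 1978). Lemma 4 applies with $B=CnJ^{-2\beta}\lesssim J\log p$ and $D=CJ\log p$. Take $k=C(s+J)\log p=o(n)$.

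Let $\mathcal H_n$ consist of the parameters whose spline coefficients are bounded by $p$. Its complement has mass at most $2Je^{-p^2/2}\le e^{-2k}$. The corresponding mean vectors have a cover of radius one with at most $e^{CJ\log p}$ elements. Thus (C3) holds with $\kappa=1$. ∎

*Corollary 3.* Condition (C3) holds with $\kappa=1$, and Lemma 4 gives $k=C(s\log p+B)$. ∎

## Appendix C. Auxiliary results

**(F1)** Let $d\ge0$ be a function of independent variables. Suppose there are functions $d_j$, not depending on the $j$th variable, with $0\le d-d_j\le1$ and $\sum_j(d-d_j)\le d$. Then $\log\mathbb Ee^{xd}\le(e^x-1)\mathbb Ed$ for all real $x$ (Boucheron, Lugosi and Massart, 2013, Theorem 6.12).

**(F2)** Markov's inequality applied to $e^{\chi_r^2/4}$ gives $\mathbb P(\chi^2_r>x)\le2^{r/2}e^{-x/4}$.

**(F3)** For an $m\times t$ standard Gaussian matrix, outside probability $2e^{-x^2/2}$ the largest singular value is at most $\sqrt m+\sqrt t+x$. When $t\le m$, the smallest is also at least $\sqrt m-\sqrt t-x$ (Davidson and Szarek, 2001, Theorem II.13).

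**(F4)** For half-$t_\nu$ scales, integration over $\lambda_1$ shows that $\lambda_1Z_1$ has density at least $c(1+|t|)^{-1-\nu}$, and that $\mathbb P(|\lambda_1Z_1|>t)\le Ct^{-\nu}$. For the horseshoe and $\tau\le t$, it follows that
$$\Pi(|\theta_j|>t\mid\tau)\asymp\tau/t,\qquad\mathbb E(\theta_j^21\{|\theta_j|\le t\}\mid\tau)\asymp\tau t .$$
Finally, the horseshoe density is
$$\pi_\tau(t)=\frac2\pi\int_0^\infty\varphi_{x^2}(t)\,\frac{\tau}{\tau^2+x^2}\,dx ,$$
so $\pi_\tau(t)\le(\tau/\tau')\pi_{\tau'}(t)$ in each coordinate whenever $\tau'\le\tau$.

## References

Bhattacharya, A., Dunson, D. B., Pati, D. and Pillai, N. S. (2016). Sub-optimality of some continuous shrinkage priors. *Stochastic Process. Appl.* 126.

Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities*. Oxford University Press.

Carvalho, C. M., Polson, N. G. and Scott, J. G. (2010). The horseshoe estimator for sparse signals. *Biometrika* 97.

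Castillo, I. and Mismer, R. (2018). Empirical Bayes analysis of spike and slab posterior distributions. *Electron. J. Stat.* 12.

Castillo, I., Schmidt-Hieber, J. and van der Vaart, A. (2015). Bayesian linear regression with sparse priors. *Ann. Statist.* 43.

Chakraborty, A., Bhattacharya, A. and Mallick, B. K. (2020). Bayesian sparse multiple regression for simultaneous rank reduction and variable selection. *Biometrika* 107.

Dalalyan, A. and Tsybakov, A. (2008). Aggregation by exponential weighting, sharp PAC-Bayesian bounds and sparsity. *Mach. Learn.* 72.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, Vol. I.

de Boor, C. (1978). *A Practical Guide to Splines*. Springer.

Dereziński, M., Khanna, R. and Mahoney, M. W. (2020). Improved guarantees and a multiple-descent curve for column subset selection and the Nyström method. *NeurIPS*.

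Deshpande, A., Rademacher, L., Vempala, S. and Wang, G. (2006). Matrix approximation and projective clustering via volume sampling. *Theory Comput.* 2.

Gao, C., van der Vaart, A. and Zhou, H. H. (2020). A general framework for Bayes structured linear models. *Ann. Statist.* 48.

Ghosal, S., Ghosh, J. K. and van der Vaart, A. (2000). Convergence rates of posterior distributions. *Ann. Statist.* 28.

Ghosal, S. and van der Vaart, A. (2007). Convergence rates of posterior distributions for noniid observations. *Ann. Statist.* 35.

Guo, Y., Ghosh, S., Weng, H. and Maleki, A. (2024). A note on the minimax risk of sparse linear regression. arXiv:2405.05344.

Jeong, S. and Ghosal, S. (2020). Unified Bayesian theory of sparse linear regression with nuisance parameters. arXiv:2008.10230.

Kumar, S., Sarkar, P., Tian, K. and Zhu, Y. (2026). High-magnetization sampling at low temperatures: Ising models and Bayesian sparse linear regression. arXiv:2609.08873.

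Li, H. and Lu, X. (2026). Bernstein–von Mises theorem for sparse generalized linear models. arXiv:2605.27137.

Piironen, J. and Vehtari, A. (2017). Sparsity information and regularization in the horseshoe and other shrinkage priors. *Electron. J. Stat.* 11.

Song, Q. and Liang, F. (2017). Nearly optimal Bayesian shrinkage for high dimensional regression. arXiv:1712.08964.

van der Pas, S., Kleijn, B. and van der Vaart, A. (2014). The horseshoe estimator: posterior concentration around nearly black vectors. *Electron. J. Stat.* 8.

van der Pas, S., Szabó, B. and van der Vaart, A. (2017). Adaptive posterior contraction rates for the horseshoe. *Electron. J. Stat.* 11.

Verzelen, N. (2012). Minimax risks for sparse regressions: ultra-high dimensional phenomenons. *Electron. J. Stat.* 6.
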